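\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Diam}{Diam}
\DeclareMathOperator{\Acr}{Across}
\DeclareMathOperator{\Aro}{Around}
\newtheorem{thm}{Theorem}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}

\title{Sharp bi-H\"older tightness of Liouville first passage percolation for $\gamma\in(0,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much renormalized Liouville first passage percolation stretches and shrinks Euclidean distances, for $\gamma\in(0,2)$ and uniformly in the mollification scale $\delta$. The largest and smallest distances between points at Euclidean distance $r\ge\delta$ are of order $r^{\xi(Q-2)}|\log r|^{-3\xi/4}$ and $r^{\xi(Q+2)}|\log r|^{3\xi/4}$. For an arbitrary nondecreasing function, an integral test decides whether it bounds the metrics from above, or from below, with a tight constant. In particular, both endpoint H\"older exponents are attained. For the Liouville quantum gravity metric, we prove that the two normalized extremes converge in law.
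\end{abstract}

\tableofcontents

\section{Introduction and main statement}

The subject of this paper is the regularity of \emph{Liouville first passage percolation} (LFPP), the family of smooth random metrics from which the \emph{Liouville quantum gravity} (LQG) metric is built. Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF} proved that for $\gamma\in(0,2)$ the renormalized metrics are tight, with limit points that are bi-H\"older equivalent to the Euclidean metric. Gwynne and Miller \cite{GM21} showed that the limit is unique, and Devlin \cite{Dev} that the convergence is almost sure. Ding and Gwynne \cite{DGsuper,DGuniq} constructed the limit in the critical and supercritical phases.

The bi-H\"older property has been understood only up to an arbitrarily small power. In the notation below, distances between points at Euclidean distance $r$ lie between $r^{\xi(Q+2)+\eps}$ and $r^{\xi(Q-2)-\eps}$ up to tight factors \cite[Proposition 28]{DDDF}, and both bounds fail for $\eps<0$ \cite[Theorem 1.7]{DFGPS}. These results do not decide the case $\eps=0$. We settle it, find the exact order of both extremes, and characterize all the moduli for which tightness holds.

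Let $W$ be a space-time white noise, let $p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$, and put
\[
\phi_\delta(x):=\sqrt\pi\int_{\delta^2}^1\int_{\R^2}p_{t/2}(x-y)\,W(dy,dt).
\]
For $\gamma\in(0,2)$ let $\xi=\gamma/d_\gamma<1$, where $d_\gamma$ is the LQG dimension of \cite{DGdim}, and let $Q=2/\gamma+\gamma/2$. Write $K=[0,1]^2$, and let $\lambda_\delta$ be the median length of the shortest left-right crossing of $K$ for $e^{\xi\phi_\delta}ds$. For a metric $d$ on $K$ set
\[
M^+(d,r):=\max_{|x-y|\le r}d(x,y),\qquad M^-(d,r):=\min_{|x-y|\ge r}d(x,y),\qquad \beta_\pm:=\xi(Q\mp2).
\]
For a nondecreasing function $\Omega:(0,\infty)\to(0,\infty)$ set
\[
H^\pm(d,\Omega):=\sup_{x\ne y}\Big(\frac{d(x,y)}{\Omega(|x-y|)}\Big)^{\pm1},\qquad
\mc I^\pm(\Omega):=\int_0^{1/2}\Big(\frac{r^{\beta_\pm}}{\Omega(r)}\Big)^{\pm2/\xi}\frac{dr}{r|\log r|^{3/2}}.
\]

\begin{thm}\label{thm:main}
Let $\gamma\in(0,2)$. Let $d_\delta$ be the internal metric on $K$ of either $\lambda_\delta^{-1}e^{\xi\phi_\delta}ds$ or $\lambda_\delta^{-1}e^{\xi p_{\delta^2/2}*\mathring h}ds$, where $\mathring h$ is a zero-boundary Gaussian free field (GFF) on a bounded domain containing $K$. The following holds for each choice of sign.
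\begin{enumerate}
\item The real random variables
\[
\log M^\pm(d_\delta,r)-\beta_\pm\log r\pm\frac{3\xi}4\log|\log r|,\qquad 0<\delta\le r\le1/2,
\]
form a tight family.
\item Let $\Omega$ be any nondecreasing positive function. If $\mc I^\pm(\Omega)<\infty$, then $(H^\pm(d_\delta,\Omega))_{\delta\in(0,1)}$ is tight. Otherwise $H^\pm(d_\delta,\Omega)\to\infty$ in probability as $\delta\to0$.
\item For every subsequential limit $d$ as $\delta\to0$, almost surely $\limsup_{r\to0}(M^\pm(d,r)/\Omega(r))^{\pm1}$ is $0$ in the first case and $\infty$ in the second.
\end{enumerate}
\end{thm}

We record some consequences and comments.
\begin{enumerate}
\item The function $\Omega(r)=r^{\beta_\pm}$ passes the test, so the bi-H\"older estimates of \cite{DDDF} hold at both endpoints. A function equal near $0$ to $r^{\beta_\pm}|\log r|^{\mp\xi/4}(\log|\log r|)^{\pm a\xi/2}$ passes if and only if $a>1$.
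\item The logarithmic exponent is thus $3\xi/4$ at a given scale, but $\xi/4$ along exceptional random scales. The test sees both, because $\Omega(r)/r^{\beta_\pm}$ is allowed to oscillate.
\item Our inputs on crossing lengths are available for every $\xi>0$, with $Q=Q(\xi)$ as in \cite{DGsuper}. With them, the proofs of parts 1 and 2 for the minus sign work for every $\xi>0$. For the plus sign we need $\gamma<2$, in Lemma \ref{lem:diam}.
\end{enumerate}

For the LQG metric, part 1 can be upgraded to convergence in law. It is convenient to write
\[
X^\pm(d,r):=\big(M^\pm(d,r)/r^{\beta_\pm}\big)^{\pm1}.
\]
Let $\phi=\lim_{\delta\to0}\phi_\delta$ and let $h=\phi+g$, where $g$ is a smooth function independent of $\phi$. The whole-plane GFF, with a suitable additive constant, has this form: take for $g$ the recentered contribution of the times $t>1$.

\begin{thm}\label{thm:law}
Let $\gamma\in(0,2)$ and let $D_h$ be the $\gamma$-LQG metric of $h$, restricted to $K\times K$. The critical chaos masses
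\[
Z^\pm:=\lim_{\delta\to0}\int_K(2|\log\delta|\mp\phi_\delta)\,\delta^2e^{\pm2(\phi_\delta+g)}dx
\]
exist almost surely in $(0,\infty)$. There are constants $c_\pm\in(0,\infty)$, not depending on $g$, such that for $s>0$
\[
\lim_{r\to0}\Pro\big(|\log r|^{3\xi/4}X^\pm(D_h,r)\le s\big)=\E\exp\big(-c_\pm Z^\pm s^{-2/\xi}\big).
\]
\end{thm}

\subsection{Strategy of the proof and relation to previous works}

The closest earlier result on logarithmic corrections is due to Ding and Gwynne \cite{DGcrit}. It concerns $M^+$ for the limiting metric at $\gamma=2$, where $\beta_+=0$, and places the logarithmic exponent between $\xi/4$ and $3\xi/4$. Like them, we view the distance across a small box as the exponential of the coarse field times a local factor, and study extreme values of the field. The model for our test is that of Hu \cite{Hu} for the minimum of a branching random walk, which treats monotone corrections.

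\paragraph{Normalizing constants.}
Part 1 of Theorem \ref{thm:main} at $r=\delta$ requires knowing $\lambda_\delta$ up to a constant factor. The error in \cite{DDDF} is $e^{O(\sqrt{|\log\delta|})}$, and it was reduced to an unspecified power of $|\log\delta|$ in \cite[Theorem 1.11]{DGpoly}. This is still too large for us, so we first remove it. We bound the total effect on a crossing length of all perturbations of the field at one scale. By convexity, doubling the strength of the perturbation at least squares the normalized effect. By a resampling argument, it increases the effect by at most a constant factor. Hence the effect is bounded. Resampling is used differently in \cite{DDDF}. Shifting the field by bump functions to steer geodesics, and searching through concentric annuli for a good one, are ideas from \cite{GMlocal,GM21,DGuniq}.

\paragraph{Extremes of the field.}
We use barrier arguments in the tradition of \cite{Bra,Aid,Mad}. At scale $2^{-k}$ they give a bound of order $k^{-3/2}$, provided that the local factors have a moment of order larger than $2/\xi$. Diameters have such a moment when $\gamma<2$. For the converse we bound second moments through martingale increments and Gebelein's inequality, so that only one-point estimates are needed. Ordering pairs of scales by the height of their thresholds removes any need for monotone corrections.

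\paragraph{Limit laws.}
The same estimates show that extreme boxes form bounded clusters that are far apart. Theorem \ref{thm:law} then follows from a Poisson approximation, along the general lines of \cite{Aid,BDZ,Mad}.

\section{The field and length observables}

We write $B(x,r)=x+[-r,r]^2$ and $\|f\|_A=\sup_A|f|$. The set of closed dyadic squares of side $2^{-k}$ is $\mc P_k$, the subset of those contained in $K$ is $\mc P_k^1$, and $x_P$ is the center of $P$. The symbol $\asymp$ denotes equality up to constant factors. Until the appendix we use the field $\phi_\delta$ with $\delta=2^{-n}$, and write $d_n,\lambda_n$ for $d_\delta,\lambda_\delta$.

\paragraph{Layers.}
The fields $\varphi_i:=\phi_{2^{-i}}-\phi_{2^{1-i}}$, $i\ge1$, are independent and smooth, with covariance $\kappa(2^i(x-y))$, where
\[
\kappa(z)=\int_1^4e^{-|z|^2/2t}\,\frac{dt}{2t},\qquad\kappa(0)=\log2.
\]
Let $\phi_{k,n}=\sum_{k<i\le n}\varphi_i$ and $\F_k=\sigma(\varphi_1,\dots,\varphi_k)$. For fixed $x$, the variables $\omega_i(x):=2^{-i}\|\nabla\varphi_i\|_{B(x,2^{2-i})}$ are i.i.d.\ with Gaussian tails, and
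\begin{equation}\label{eq:osc}
|\phi_{0,k}-\phi_{0,k}(x)|\le6o_k(x)\ \text{ on }B(x,2^{2-k}),\qquad o_k(x):=\sum_{i\le k}2^{i-k}\omega_i(x).
\end{equation}

\paragraph{Lengths.}
The $f$-length of a path $\pi$ is $\int_\pi e^{\xi f}ds$. For a rectangle $R$ with two opposite sides marked, $L(R;f)$ is the least $f$-length of a crossing. For the closed annulus between $\partial B(x,r)$ and $\partial B(x,2r)$, we let $\Acr(x,r;f)$ and $\Aro(x,r;f)$ be the infimal $f$-lengths of a crossing and of a circuit separating the two boundaries. This annulus is a union of four $4r\times r$ rectangles. Their short crossings bound $\Acr$ from below, and their long crossings bound $\Aro$ from above.

From \cite[Theorem 1 and Section 6.2]{DDDF} we use that, for every fixed rectangle $R$ and every $q\in\R$,
\begin{equation}\label{eq:input}
\sup_n\E\big[(L(R;\phi_{0,n})/\lambda_n)^q\big]<\infty,\qquad\lambda_n=2^{-n(1-\xi Q)+o(n)}.
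\end{equation}
By scaling, $L(x+2^{-k}R;\phi_{k,n})$ has the law of $2^{-k}L(R;\phi_{0,n-k})$, and it is independent of $\F_k$. Hence, for $R\subset B(0,4)$, the ratio
\begin{equation}\label{eq:local}
L(x+2^{-k}R;\phi_{0,n})\big/\big(2^{-k}\lambda_{n-k}e^{\xi\phi_{0,k}(x)}\big)
\end{equation}
has all positive and negative moments bounded uniformly in $0\le k\le n$. The same is true for $\Acr$ and $\Aro$ at scale $2^{-k}$.

\section{The normalizing constants}

\begin{Prop}\label{prop:lambda}
We have $\lambda_n\asymp2^{-n(1-\xi Q)}$.
\end{Prop}

In this section $\psi=\phi_{0,n}$, and constants do not depend on $n$. Let $\mc L(g):=\Acr(0,1;g)$. This is the distance between $A_1=B(0,1)$ and $A_2=\overline{\R^2\setminus B(0,2)}$. All $L^q$ norms of $\mc L(\psi)$ are of order $\lambda_n$.

Let $F=\kappa*e^{-|\cdot|}$, so that $F(z)\asymp e^{-|z|}$, and put $f_{x,k}=F(2^k(\cdot-x))$. For $1\le k\le n$ and $T>0$ define
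\[
I_{x,k}(g,T):=\mc L(g+Tf_{x,k})-\mc L(g-Tf_{x,k}),\qquad\Sigma_k(T):=4^k\int_{\R^2}\E I_{x,k}(\psi,T)\,dx.
\]
The latter is finite, because
\begin{equation}\label{eq:crude}
0\le I_{x,k}(g,T)\le C_T\,\mc L(g)e^{-|x|}.
\end{equation}

\subsection{Convexity and screening}

\begin{Lem}\label{lem:convex}
We have $\Sigma_k(T)^2\le C_T\lambda_n\Sigma_k(2T)$.
\end{Lem}

\begin{proof}
The map $s\mapsto\mc L(g+sf_{x,k})$ is nondecreasing and locally Lipschitz. Let $\partial_x(g)\ge0$ be its upper right derivative at $0$, and let $m(s)=4^k\int\E\,\partial_x(\psi+sf_{x,k})\,dx$. Then $\Sigma_k(T)=\int_{-T}^Tm(s)ds$. If $\pi$ is a geodesic for $\mc L(\psi)$, then $\partial_x(\psi)\le\xi\int_\pi f_{x,k}e^{\xi\psi}ds$. Integrating in $x$ gives $m(0)\le C\lambda_n$.

The Gaussian variable $G_x=4^k\int\varphi_k(y)e^{-2^k|y-x|}dy$ has a constant variance $\sigma^2$, and $\Cov(G_x,\psi(\cdot))=f_{x,k}$. By the Cameron--Martin formula,
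\[
m(s)=e^{-s^2\sigma^2/2}\,4^k\int\E[\partial_x(\psi)e^{sG_x}]\,dx.
\]
Cauchy--Schwarz gives $m(s)^2\le e^{s^2\sigma^2}m(0)m(2s)$. It remains to use $\Sigma_k(T)^2\le2T\int_{-T}^Tm(s)^2ds$.
\end{proof}

The next lemma says that a good annulus limits the effect of an arbitrary change of the field inside it.

\begin{Lem}\label{lem:screen}
For every $A'$ there is $T$ with the following property. Let $r=2^{-k}\le1/8$, and let $g,g'$ be continuous functions with $|g-g'|\le A'f_{x,k}$ outside $B(x,r)$ and $\Aro(x,r;g)<A'\Acr(x,r;g)$. Then
\[
\mc L(g-Tf_{x,k})\le\mc L(g')\le\mc L(g+Tf_{x,k}).
\]
\end{Lem}

\begin{proof}
Let $(g_1,g_2)$ be $(g-Tf_{x,k},g')$ or $(g',g+Tf_{x,k})$. For large $T$ we have $g_1\le g_2$ outside $B(x,r)$. Moreover, on the annulus, $g_1\le g+c_1$ and $g_2\ge g+c_2$ for constants with $(1+A')e^{\xi c_1}\le e^{\xi c_2}$. Given a path $\pi$ from $A_1$ to $A_2$, we must find one whose $g_1$-length is at most the $g_2$-length of $\pi$. If $\pi$ avoids $B(x,r)$, take $\pi$ itself.

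Otherwise $\pi$ crosses the annulus. Let $\ell$ be the $g$-length of its part in the annulus, and let $\Gamma$ be a separating circuit of $g$-length at most $A'\ell$. Follow $\pi$ until its first visit to $\Gamma$, then an arc of $\Gamma$, then $\pi$ after its last visit to $\Gamma$. If the initial piece enters the interior of $B(x,r)$, then $\Gamma$ meets $A_1$, because $A_1$ is path-connected and not contained in $B(x,2r)$. In that case discard this piece and start on $\Gamma\cap A_1$. Do the same at the other end. The new path avoids the interior of $B(x,r)$, and outside $B(x,2r)$ it is part of $\pi$. Its $g_1$-length in the annulus is at most $e^{\xi c_1}(1+A')\ell\le e^{\xi c_2}\ell$, as required.
\end{proof}

\subsection{A bound on the total influence}

Set
\[
\Upsilon_{x,k}:=1+\frac{2^{-k}\lambda_{n-k}\exp\big(\xi\max_{B(x,2^{1-k})}\phi_{0,k}\big)}{\Acr(x,2^{-k};\psi)}.
\]
By \eqref{eq:osc} and \eqref{eq:local}, all moments of this weight are bounded.

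\begin{Lem}\label{lem:influence}
There are $T$ and $C$ such that $4^k\int\E[\Upsilon_{x,k}I_{x,k}(\psi,2T)]\,dx\le C\lambda_n$ for $1\le k\le n$.
\end{Lem}

\begin{proof}
\textit{Step 1:} Shells. Fix $x$ and $k$. For $l\ge0$ let $r_l=2^{l-k}$ and $\mc C_l=B(x,r_l)\times(0,r_l^2]$, and let $\mc C_{-1}=\emptyset$. Let $\eta_l$ and $\eta_l'$ be the contributions to $\psi$ and to $\phi_{k,n}$ of the noise in the shell $\mc C_l\setminus\mc C_{l-1}$. Define the independent variables
\[
U_l:=\sup_{y\notin B(x,2r_l)}e^{2|y-x|/r_l}|\eta_l(y)|+1_{l\ge1}\Big(r_l\|\nabla\eta_l\|_{B(x,r_l/4)}+2^l\|\eta_l'\|_{B(x,r_l/4)}\Big).
\]
They have uniform Gaussian tails. To see this, rescale so that $x=0$ and $r_l=1$. Each derivative of $\eta_l$ has variance at most $Ce^{-c|y|^2}$ at $y\notin B(0,3/2)$. If $l\ge1$ and $y\in B(0,1/3)$, every point $(z,t)$ of the shell has $t\ge1/4$ or $|z-y|\ge1/6$. So at such $y$ the derivatives of $\eta_l$ have bounded variance, and those of $\eta_l'$, which involve only $t\le4^{-l}$, have variance at most $Ce^{-c4^l}$. Sobolev's inequality bounds $\E U_l$, and Fernique's theorem gives the tails.

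For $0\le m\le k$, let $\Theta_m$ be the ratio $\Aro/\Acr$ at $(x,r_m)$ for the field $\eta_m+\eta_{m+1}+\eta_{m+2}$. Every other $\eta_l$ oscillates by at most $C2^{-|l-m|}U_l$ on this annulus, so
\begin{equation}\label{eq:theta}
\Big|\log\Theta_m-\log\frac{\Aro(x,r_m;\psi)}{\Acr(x,r_m;\psi)}\Big|\le C\sum_l2^{-|l-m|}U_l.
\end{equation}
By \eqref{eq:local}, the $\Theta_m$ are tight, uniformly in $m,k,n$. Similarly, for $m\ge3$ let $\Upsilon^{(m)}$ be defined like $\Upsilon=\Upsilon_{x,k}$, using only the shells $l<m$. Then
\begin{equation}\label{eq:ups}
|\log\Upsilon-\log\Upsilon^{(m)}|\le C\sum_{l\ge m}2^{-l}U_l,\qquad\text{and hence}\quad\|\Upsilon^{(m)}\|_2\le C.
\end{equation}

\textit{Step 2:} Good scales. Call $m$ \emph{good} if $\Theta_m\le A$ and $U_l\le A2^{|l-m|/2}$ for all $l\ge0$. The number $\mathsf b$ of indices in $[0,m]$ that are not good satisfies
\[
\mathsf b\le\sum_{m'\le m}1_{\Theta_{m'}>A}+\sum_lN_l,\qquad N_l:=\#\{m'\le m:U_l>A2^{|l-m'|/2}\}.
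\]
The $N_l$ are independent, vanish unless $U_l>A2^{(l-m)_+/2}$, and are at most $1+4\log_2^+(U_l/A)$. The $\Theta_{m'}$ are independent along each residue class modulo $3$. H\"older's inequality with four factors therefore gives $\E2^{7\mathsf b}\le2^{m+2}$ for large $A$. Consequently, for any $m_0$ and all $m\le k$,
\begin{equation}\label{eq:nogood}
\Pro(\text{no index in }[m_0,m]\text{ is good})\le C_{m_0}2^{-6m}.
\end{equation}
Fix such an $A$, large enough that also $\Pro(U_l\le A2^{(m-l)/2}\text{ for all }l<m)\ge1/2$ for every $m$.

\textit{Step 3:} Resampling. Let $\tilde\psi$ be obtained by resampling the shells $l<m$. Given $W$ for which $m$ is good, $m$ remains good with probability at least $1/2$. When it does, $|\psi-\tilde\psi|\le CAf_{x,k-m}$ outside $B(x,r_m)$, and by \eqref{eq:theta} the ratio $\Aro/\Acr$ of $\tilde\psi$ at $(x,r_m)$ is at most $Ae^{CA}$. Let $T$ be given by Lemma \ref{lem:screen} for $A'=1+CA+Ae^{CA}$. Then choose $m_0\ge3$ such that $2Tf_{x,k}\le f_{x,k-m}$ outside $B(x,r_m)$ for all $m\ge m_0$.

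For $m_0\le m\le k-3$, the lemma with $g=\tilde\psi$ and $g'=\psi\pm2Tf_{x,k}$ gives $I_{x,k}(\psi,2T)\le I_{x,k-m}(\tilde\psi,T)$ on the event above. Let $\mc G_m$ be generated by the shells $l\ge m$. Averaging over the resampled noise,
\begin{equation}\label{eq:resample}
I_{x,k}(\psi,2T)\,1_{m\text{ good}}\le2\,\E[I_{x,k-m}(\psi,T)\mid\mc G_m].
\end{equation}

Let $m^*$ be the first good index in $[m_0,k-3]$. Let $E_m$ be the event that each $m'\in[m_0,m-3]$ satisfies $\Theta_{m'}>A$, or $U_l>A2^{|l-m'|/2}$ for some $l<m$. If $m$ is good, no $U_l$ with $l\ge m$ can spoil an index $m'<m$. Hence $\{m^*=m\}\subset E_m$. The pair $(E_m,\Upsilon^{(m)})$ is independent of $\mc G_m$, and $\Upsilon\le C\Upsilon^{(m)}$ when $m$ is good. By \eqref{eq:ups}--\eqref{eq:resample} and Cauchy--Schwarz,
\[
\E[\Upsilon I_{x,k}(\psi,2T);m^*=m]\le C\,\E[\Upsilon^{(m)};E_m]\,\E I_{x,k-m}(\psi,T)\le C8^{-m}\,\E I_{x,k-m}(\psi,T).
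\]
The event that $m^*$ does not exist contributes at most $C8^{-k}\lambda_ne^{-|x|}$, by \eqref{eq:crude} and \eqref{eq:nogood}.

\textit{Step 4:} Conclusion. Let $\Sigma^*=\max_{1\le j\le n}\Sigma_j(T)<\infty$. Summing over $m$ and integrating in $x$,
\[
\Sigma_k(2T)\le4^k\int\E[\Upsilon_{x,k}I_{x,k}(\psi,2T)]\,dx\le C(\lambda_n+\Sigma^*).
\]
Lemma \ref{lem:convex} now gives $(\Sigma^*)^2\le C\lambda_n(\lambda_n+\Sigma^*)$. Thus $\Sigma^*\le C\lambda_n$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lambda}]
For $k\ge3$ define the $\F_k$-measurable variable
\[
\mc T_k:=\min_\pi\sum_{P\in\mc P_k,\ P\cap\pi\ne\emptyset}2^{-k}\exp\big(\xi\max_{3P}\phi_{0,k}\big),
\]
where $\pi$ runs from $A_1$ to $A_2$ and $3P$ is the concentric square of triple side. Let $n\ge k$. If a geodesic for $\mc L(\psi)$ meets $P$, it crosses the annulus at $(x,2^{-k})$ for every $x\in P$. Testing $\mc L(\psi-2Tf_{x,k})$ on this geodesic gives $I_{x,k}(\psi,2T)\ge c\Acr(x,2^{-k};\psi)$. Since $3P\subset B(x,2^{1-k})$, Lemma \ref{lem:influence} yields
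\begin{equation}\label{eq:Tk}
\lambda_{n-k}\,\E\mc T_k\le C\lambda_n.
\end{equation}
Joining centers of squares by segments shows that $\mc L(\phi_{0,k})\le C\mc T_k$. Hence $\lambda_{n-k}\lambda_k\le C\lambda_n$.

Conversely, as in \cite[Proposition 26]{DDDF}, surround each square of a minimizer for $\mc T_k$ by the shortest long crossings, for $\phi_{k,n}$, of the four rectangles forming $3P\setminus P$. These crossings connect $A_1$ to $A_2$, so $\E[\mc L(\psi)\mid\F_k]\le C\lambda_{n-k}\mc T_k$. By \eqref{eq:Tk} with $n=k$ we have $\E\mc T_k\le C\lambda_k$. Hence $\lambda_n\asymp\lambda_k\lambda_{n-k}$. It follows that $|\log\lambda_{mk}-m\log\lambda_k|\le Cm$. Divide by $m$, let $m\to\infty$ and use \eqref{eq:input}.
\end{proof}

\section{Extremes of the field}\label{sec:extremes}

Fix a sign and set
\[
V_k(x):=2k\log2\mp\phi_{0,k}(x),\qquad\mu_k(x):=4^ke^{-2V_k(x)},\qquad\mc B_u:=\{V_k\ge-u\text{ on }K\text{ for all }k\ge0\},
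\]
where $u\ge0$. Extreme distances correspond to low values of $V_k$, since by Proposition \ref{prop:lambda}
\begin{equation}\label{eq:dict}
\big(2^{k\beta_\pm}\,\lambda_n^{-1}2^{-k}\lambda_{n-k}e^{\xi\phi_{0,k}(x)}\big)^{\pm1}\asymp e^{-\xi V_k(x)},\qquad k\le n.
\end{equation}

\subsection{Random walk estimates}

Let $S$ be a random walk from $0$ with $N(0,\log2)$ steps. We use two classical facts. First, for $z\ge0$,
\begin{equation}\label{eq:rw1}
\Pro(S_i\ge-z-i^{1/10}\text{ for }i\le j)\le C(1+z)(1+j)^{-1/2}.
\end{equation}
See \cite[Theorem 3.2]{PP} for $z=1$. For larger $z$, prepend $\lceil z^2\rceil$ steps that stay positive and end above $z$, which has probability at least $c/z$. Second, there is a continuous function $\mc R$ with $\mc R(v)\sim v$ at infinity such that, for $y\ge0$ and locally uniformly in $v\ge0$,
\begin{equation}\label{eq:rw2}
\sqrt j\;\Pro\big(\min_{i\le j}S_i\ge-v,\ S_j+v\ge y\sqrt{j\log2}\big)\longrightarrow c\,\mc R(v)e^{-y^2/2};
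\end{equation}
see for instance \cite{DW}.

Given $x$ and $k$, let $\hat\Pro$ have density $\mu_k(x)$ with respect to $\Pro$. Under $\hat\Pro$ the layers remain independent, and $\varphi_i$ is shifted by $\pm2\kappa(2^i(\cdot-x))$ for $i\le k$. So $(V_i(x))_{i\le k}$ has the law of $S$, and the $\omega_i(x)$ still have uniform Gaussian tails. Dropping $x$ from the notation, for $i\le k$ and $\Psi\ge0$ we have
\begin{equation}\label{eq:tilt}
4^k\,\E[\Psi\mid\F_i]=\mu_i\,\hat\E[e^{2V_k}\Psi\mid\F_i].
\end{equation}

\begin{Lem}\label{lem:ballot}
Let $0\le N\le k$, $j=k-N$, $b,b'\in\R$ and $z\ge0$. Let $\mc S$ be the event that $V_k\in[b',b'+1]$ and that
\[
V_{N+i}\ge b\quad\text{and}\quad V_{k-i}\ge V_k-z-i^{1/10}\qquad\text{for }0\le i\le j/3.
\]
Put $\Pi=(1+(V_N-b)_+)(1+z)(1+j)^{-3/2}$. If $\chi\ge0$ depends only on the layers of index greater than $k-l$, where $0\le l\le j$, then
\[
\hat\E[\chi;\mc S\mid\F_N]\le C(1+l)^{3/2}\,\Pi\;\hat\E[\chi^2]^{1/2}.
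\]
Moreover, for $q\ge0$, we have $\hat\E[\exp(q\sum_{N<i\le k}2^{i-k}\omega_i);\mc S\mid\F_N]\le C_q\Pi$.
\end{Lem}

\begin{proof}
The first bound is trivial if $1+l\ge j/6$. Otherwise split the $j$ steps into three thirds. Given all layers outside the middle third, the condition on $V_k$ has probability at most $Cj^{-1/2}$. By \eqref{eq:rw1}, the condition on the first third has probability at most $C(1+(V_N-b)_+)j^{-1/2}$. Given the last $l$ layers, \eqref{eq:rw1} for the reversed walk bounds the probability of the condition on the last third by $C(1+z+l+|V_k-V_{k-l}|)j^{-1/2}$. Now apply Cauchy--Schwarz. The second bound follows from the first, because $\exp(q\sum_l2^{-l}\omega_{k-l})\le1+\sum_l2^{-l}e^{2q\omega_{k-l}}$ by convexity.
\end{proof}

For second moments we use the following observation. Suppose that $\Psi(x)$ is a bounded function of $\F_N$ and $(\varphi_i(x))_{N<i\le k}$, and put $\Delta_i(x)=\E[\Psi(x)\mid\F_i]-\E[\Psi(x)\mid\F_{i-1}]$. Gebelein's inequality \cite{Geb} states that functions of two jointly Gaussian variables with correlation $\rho$ have correlation at most $|\rho|$. Applied to $\varphi_i(x)$ and $\varphi_i(y)$ given $\F_{i-1}$, it yields
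\begin{equation}\label{eq:geb}
\Cov(\Psi(x),\Psi(y)\mid\F_N)\le\sum_{N<i\le k}\kappa(2^i(x-y))\,\E[\Delta_i(x)^2+\Delta_i(y)^2\mid\F_N].
\end{equation}

\subsection{Upper bound at a single scale}

Let $\mc E_j(x,b,z)$ be the event that $V_i(x)\ge\max(-u,b-(j-i)^{1/10})$ for all $i<j$ and $V_j(x)-b\in[z,z+1]$. By \eqref{eq:tilt} and Lemma \ref{lem:ballot},
\begin{equation}\label{eq:first}
4^j\,\E[e^{qo_j(x)};\mc E_j(x,b,z)]\le C_q(1+u)(1+z_+)(1+j)^{-3/2}e^{2b+2z}.
\end{equation}

\begin{Prop}\label{prop:upper}
We have $\Pro(\mc B_u)\to1$ as $u\to\infty$. For every closed square $\mathsf S\subset K$, every $k\ge0$ and every $a\in\R$,
\begin{equation}\label{eq:barrier}
\Pro\big(\mc B_u,\ \exists j\le k:\min_{\mathsf S}V_j\le a-(k-j)^{1/10}\big)\le C(1+u)\Big(|\mathsf S|+\frac1{1+k}\Big)\frac{e^{2a}}{(1+k)^{3/2}}.
\end{equation}
If $p>2$, and each $Y_P\ge0$ is independent of $\F_k$ with $\E e^{pY_P}\le A$, then
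\begin{equation}\label{eq:upper}
\Pro\Big(\mc B_u,\ \min_{P\in\mc P_k^1}\big(V_k(x_P)-6o_k(x_P)-Y_P\big)\le a\Big)\le C_pA(1+u)\frac{e^{2a}}{(1+k)^{3/2}}.
\end{equation}
\end{Prop}

\begin{proof}
Put $b_j=a-(k-j)^{1/10}$, so that $b_i\ge b_j-(j-i)^{1/10}$ for $i<j$. At most $C4^j(|\mathsf S|+2^{-j})$ squares of $\mc P_j$ meet $\mathsf S$. Fix a point of $\mathsf S$ in each. Suppose that $\mc B_u$ holds and that $j$ is the first index with $\min_{\mathsf S}V_j\le b_j$. By \eqref{eq:osc}, one of the chosen points satisfies $\mc E_j(x,b_j,z)$ for an integer $z\le6o_j(x)$, and then $1\le e^{18o_j(x)-3z_+}$. Summing \eqref{eq:first} over $z$ bounds the probability of this by
\[
C(1+u)(|\mathsf S|+2^{-j})(1+j)^{-3/2}e^{2b_j}.
\]
The sum over $j\le k$ gives \eqref{eq:barrier}. The same argument with $b_j=-u$, applied to the first index at which $\mc B_u$ fails, gives $\Pro(\mc B_u^c)\le C(1+u)e^{-2u}$.

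For \eqref{eq:upper}, we may assume by \eqref{eq:barrier} that $V_j>b_j$ on $K$ for all $j\le k$. Then some $P$ satisfies $\mc E_k(x_P,a,z)$ with $0\le z\le6o_k(x_P)+Y_P$. Insert the factor $e^{p(6o_k(x_P)+Y_P-z)}\ge1$, and use \eqref{eq:first} and $\sum_z(1+z)e^{-(p-2)z}<\infty$.
\end{proof}

\subsection{Lower bound over an arbitrary set of scales}

Let $K'=[1/4,3/4]^2$, and let $\mc A_k(a)\in\F_k$ be the event that $V_k\le a$ on all of $B(x,2^{-k})$ for some $x\in K'$.

\begin{Prop}\label{prop:lower}
For every $\eta>0$ there are constants $A,C$ and, for all large $N$, events $\mc H_N\in\F_N$ of probability at least $1-\eta$ with the following property. Let $\mc K$ be a set of integers in $[2N,4N)$, let $|a_k|\le N^{1/4}$ for $k\in\mc K$, and put $w=N^{-3/2}\sum_{k\in\mc K}e^{2a_k}$. Then on $\mc H_N$,
\[
\Pro\Big(\bigcup_{k\in\mc K}\mc A_k(a_k+A)\ \Big|\ \F_N\Big)\ge(1-\eta)\frac w{w+C}.
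\]
\end{Prop}

\begin{proof}
\textit{Step 1:} The event $\mc H_N$. For a $\star$-scale invariant field with smooth compactly supported kernel, cut off at scale $2^{-N}$, the analogue of $\sqrt N\int_{K'}\mu_N$ converges in probability to an almost surely positive limit \cite{DRSVa,DRSVb}. The covariance of that field differs from that of $\phi_{0,N}$ by a bounded amount. Kahane's convexity inequality \cite{Kah}, applied to $t\mapsto e^{-\theta t}$ with $\theta$ large, shows that $(\sqrt N\int_{K'}\mu_N)^{-1}$ is tight.

Let $\mc X=\{x\in K':b^{-1}\le V_N(x)/\sqrt N\le b\}$. By \eqref{eq:rw2}, for fixed $u$, $\limsup_N\E[\sqrt N\int_{K'\setminus\mc X}\mu_N;\mc B_u]$ tends to $0$ as $b\to\infty$. So for large $b$ and $N$, the event
\[
\mc H_N:=\Big\{\int_{\mc X}\mu_N\ge b^{-1}N^{-1/2},\ \ \|o_N\|_K\le2^N\Big\}
\]
has probability at least $1-\eta$. From now on we work on $\mc H_N$, expectations are conditional on $\F_N$, and constants depend on $b$.

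\textit{Step 2:} First moment. Define
\[
\Psi^k(x):=4^k\,1\{V_i(x)\ge a_k\text{ for }N\le i\le k,\ V_k(x)\le a_k+1\},\qquad\Xi:=\sum_{k\in\mc K}\int_{\mc X}\Psi^k(x)\,dx.
\]
For $x\in\mc X$ we have $V_N(x)-a_k\asymp\sqrt N$. The reflection principle for an interpolating Brownian motion gives $\hat\Pro(\Psi^k(x)>0)\ge c/N$. By \eqref{eq:tilt},
\begin{equation}\label{eq:mean}
\E\Psi^k(x)\ge c\,\mu_N(x)e^{2a_k}/N,\qquad\text{and so}\quad\E\Xi\ge cw.
\end{equation}
Since $2^{N-k}o_N\le1$, Lemma \ref{lem:ballot} gives $\E[e^{o_k(x)}\Psi^k(x)]\le C\,\E\Psi^k(x)$. Let $\Xi'\le\Xi$ be obtained by also requiring $1+6o_k(x)\le A$. For large $A$ we have $\E\Xi'\ge(1-\eta/2)\E\Xi$. By \eqref{eq:osc}, $\Xi'>0$ implies the event in the statement.

\textit{Step 3:} Variance. Let $\Psi_i^k=\E[\Psi^k\mid\F_i]$. For $N<i\le k'$, \eqref{eq:tilt} and Lemma \ref{lem:ballot} give
\[
4^{-i}\Psi_i^{k'}\le Ce^{-(V_i-a_{k'})}(1+k'-i)^{-3/2}.
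\]
In each product $\Psi_i^k\Psi_i^{k'}$, apply this bound to the factor with the lower threshold, say $a_{k'}\le a_k$. Summing over $k'$ yields
\[
4^{-i}\Big(\sum_{k\ge i}\Psi_i^k\Big)^2\le C\sum_{k\ge i}\Psi_i^k\,e^{-(V_i-a_k)}.
\]
The terms with $k<i$ do not contribute to the $i$th martingale increment of $\sum_k\Psi^k$. So \eqref{eq:geb} gives
\[
\Var\Xi\le C\sum_{k\in\mc K}\int_{\mc X}\E\Big[\Psi^k\sum_{N<i\le k}e^{-(V_i-a_k)}\Big]dx.
\]
Use \eqref{eq:tilt}, split according to $V_i-a_k\in[z,z+1]$, and apply Lemma \ref{lem:ballot} before and after time $i$. The integrand is at most
\[
C\mu_Ne^{2a_k}\sum_{N<i\le k}\sum_{z\ge0}\frac{\sqrt N\,(1+z)^2e^{-z}}{(i-N)^{3/2}(1+k-i)^{3/2}}\le C\mu_Ne^{2a_k}/N.
\]
By \eqref{eq:mean}, $\Var\Xi\le C\,\E\Xi$. The result follows from $\Pro(\Xi'>0)\ge(\E\Xi')^2/\E\Xi^2$.
\end{proof}

\begin{Prop}\label{prop:io}
If a real sequence satisfies $\sum_kk^{-3/2}e^{2a_k}=\infty$, then almost surely $\mc A_k(a_k)$ occurs for infinitely many $k$.
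\end{Prop}

\begin{proof}
Fix $\eta$, and let $A$ be as above. Replace $a_k$ by $\min(a_k-A,\log k)$ and discard the indices at which this is negative. The series still diverges. Apply Proposition \ref{prop:lower} with $N=2^j$, keeping only one parity of $j$, chosen so that the resulting lower bounds $q_N$ have infinite sum. The event for $N$ belongs to $\F_{4N}$. By L\'evy's conditional Borel--Cantelli lemma, infinitely many of these events occur on $\{\sum_Nq_N1_{\mc H_N}=\infty\}$. This set has probability at least $1-\eta$. Indeed, otherwise the sum would be bounded on an event $E$ with $\Pro(E)>\eta$, whereas its integral over $E$ is at least $\sum_Nq_N(\Pro(E)-\eta)=\infty$. Now let $\eta\to0$.
\end{proof}

\section{Tightness of the moduli}\label{sec:tight}

\subsection{Estimates at a given scale}

\begin{Lem}\label{lem:diam}
If $\gamma<2$ and $2<p<4/\gamma$, then $\sup_n\E[\Diam(K,d_n)^{p/\xi}]<\infty$.
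\end{Lem}

\begin{proof}
We chain as in \cite[Proposition 27]{DDDF}. The long crossings of the four halves of a dyadic square form a connected set, which meets the corresponding set of each child. Thus
\[
\lambda_n\Diam(K,d_n)\le C\sum_{k=0}^n\max_RL(R;\phi_{0,n})+C2^{-n}\max_Ke^{\xi\phi_{0,n}},
\]
where $R$ ranges over the halves of squares of $\mc P_k^1$. By the Cameron--Martin formula, $\E e^{p\phi_{0,k}(x)+6po_k(x)}\le C2^{kp^2/2}$. Bound the $(p/\xi)$th power of each maximum by a sum, and use \eqref{eq:osc}, \eqref{eq:input} and Proposition \ref{prop:lambda}. The $k$th term has moment of order $p/\xi$ at most $C\lambda_n^{p/\xi}2^{k(2-pQ+p^2/2)}$, and so does the last term with $k=n$. Since $2-pQ+p^2/2=(p-\gamma)(p-4/\gamma)/2<0$, Minkowski's inequality concludes.
\end{proof}

Write $X_k=X^\pm(d_n,2^{-k})$.

\begin{Prop}\label{prop:scale}
For all $n\ge0$, $k\ge1$ and $s>0$,
\begin{equation}\label{eq:Xup}
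\Pro(\mc B_u,\ X_k>s)\le C(1+u)k^{-3/2}s^{-2/\xi}.
\end{equation}
For $2\le k\le n$, $a\in\R$ and $\eps>0$,
\begin{equation}\label{eq:Xlow}
\Pro(X_k\le\eps e^{-\xi a}\mid\F_k)\le C\eps\quad\text{on }\mc A_k(a).
\end{equation}
\end{Prop}

\begin{proof}
\textit{Step 1:} The bound \eqref{eq:Xup} for $k\le n-2$. The quantity $M^+(d_n,2^{-k})$ is at most twice the largest internal diameter of a square of $\mc P_k^1$. By \eqref{eq:osc}, \eqref{eq:dict} and scaling,
\begin{equation}\label{eq:decor}
X_k\le C\max_{P\in\mc P_k^1}\exp\big(-\xi(V_k(x_P)-6o_k(x_P)-Y_P)\big),
\end{equation}
where $Y_P$ is independent of $\F_k$ and has the law of $\xi^{-1}\log^+\Diam(K,d_{n-k})$. Apply \eqref{eq:upper} and Lemma \ref{lem:diam}.

For the minus sign, a path between two points at distance at least $2^{-k}$ crosses the annulus at $(x_P,2^{-k-3})$ for some $P\in\mc P_{k+2}^1$. So \eqref{eq:decor} holds with $k+2$ on the right side, and with variables $Y_P$ that have all exponential moments bounded, by \eqref{eq:input}.

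\textit{Step 2:} The bound \eqref{eq:Xup} for $k>n-2$. By \eqref{eq:upper} for both signs, $\|\phi_{0,n}\|_K\le2n\log2-\frac12\log n$ with probability tending to one. Hence $2^{-2\xi n}n^{\xi/2}\le\lambda_n\le2^{2\xi n}n^{-\xi/2}$ for large $n$. With Proposition \ref{prop:lambda}, this forces $\beta_+<1<\beta_-$. Comparison with Euclidean length then gives $X_k\le C2^{-c(k-n)}e^{-\xi\min_KV_n}$. Apply \eqref{eq:upper} at level $n$; the geometric factor absorbs the ratio $(k/(1+n))^{3/2}$.

\textit{Step 3:} The bound \eqref{eq:Xlow}. Condition on $\F_k$ and choose $x$ as in the definition of $\mc A_k(a)$. Then
\[
\lambda_nM^+(d_n,2^{-k})\ge\Acr(x,2^{-k-1};\phi_{0,n}),\qquad\lambda_nM^-(d_n,2^{-k})\le L(B(x,2^{-k-1});\phi_{0,n}).
\]
By \eqref{eq:dict}, in both cases $X_k\ge ce^{-\xi a}\chi$, where $\chi$ is a normalized crossing length for $\phi_{k,n}$ or its reciprocal. By \eqref{eq:input}, $\E[\chi^{-1}\mid\F_k]\le C$.
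\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We treat $d_n$ here. The remaining cases are reduced to this one in the appendix.

\textit{Step 1:} A given scale. By \eqref{eq:Xup}, $k^{3\xi/4}X_k$ is tight. Apply Proposition \ref{prop:lower} with $N=\lfloor k/2\rfloor$, $\mc K=\{k\}$ and $a_k=\frac34\log k+t$, so that $w\ge e^{2t}$. Taking $\eta$ small and then $t$ large, and using \eqref{eq:Xlow}, we see that $(k^{3\xi/4}X_k)^{-1}$ is tight over $k\le n$; bounded values of $k$ are covered by \eqref{eq:input}. Since $M^\pm(d,r)$ is monotone in $r$, part 1 follows.

\textit{Step 2:} Convergent integral. Put $s_k=(2^{k\beta_\pm}\Omega(2^{-k}))^{\pm1}$. Since $\Omega$ is monotone, $\mc I^\pm(\Omega)$ is finite if and only if $\sum_kk^{-3/2}s_k^{-2/\xi}$ is finite. Shifting the index of $s_k$ does not affect this condition. By monotonicity again,
\[
\sup_{r\le2^{-k_0}}\Big(\frac{M^\pm(d_n,r)}{\Omega(r)}\Big)^{\pm1}\le C\sup_{k\ge k_0}\frac{X_k}{s_{k\pm1}},
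\]
and \eqref{eq:Xup} gives, uniformly in $n$,
\begin{equation}\label{eq:sum}
\Pro\Big(\sup_{k\ge k_0}\frac{X_k}{s_{k\pm1}}>s\Big)\le\Pro(\mc B_u^c)+C(1+u)s^{-2/\xi}\sum_{k\ge k_0}k^{-3/2}s_{k\pm1}^{-2/\xi}.
\end{equation}
Take $k_0=1$, and choose $u$ and then $s$ large. Pairs at distance greater than $1/2$ are controlled by $X_1$, so $H^\pm(d_n,\Omega)$ is tight. The event in \eqref{eq:sum} is open for the uniform topology, so the bound passes to subsequential limits. Letting $k_0\to\infty$ and then $u\to\infty$, for each $s>0$, shows that the limsup in part 3 vanishes.

\textit{Step 3:} Divergent integral. Fix $s,\eps>0$ and $k_0\ge2$, and define $a_k$ by $\eps e^{-\xi a_k}=s\,s_k$. By Proposition \ref{prop:io}, the first $k\ge k_0$ for which $\mc A_k(a_k)$ occurs is an almost surely finite stopping time. Choose $k_1$ so that it exceeds $k_1$ with probability at most $\eps$. Applying \eqref{eq:Xlow} at this time gives, for all $n\ge k_1$,
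\begin{equation}\label{eq:div}
\Pro\Big(\max_{k_0\le k\le k_1}X_k/s_k\ge s\Big)\ge1-C\eps.
\end{equation}
As $H^\pm(d_n,\Omega)\ge X_k/s_k$, this completes part 2. The event in \eqref{eq:div} is closed, so the bound passes to subsequential limits. Since $s,\eps,k_0$ are arbitrary, part 3 follows. \qed

\section{Limit laws}

We now prove Theorem \ref{thm:law}. For a whole-plane GFF plus a continuous function, such as $h$, the LQG metric is a length metric inducing the Euclidean topology, with the following properties \cite[Theorem 1.2]{GM21}.
\begin{itemize}
\item Its internal metric on an open set is determined by the field on that set.
\item Adding a continuous function $f$ to the field multiplies the length element by $e^{\xi f}$.
\item For fixed $r>0$ and $x$, almost surely $D_h(x+r\,\cdot,x+r\,\cdot)=r^{\xi Q}D_{h(x+r\cdot)}$.
\end{itemize}
The internal diameter of a square in an open neighborhood has moments of order $p/\xi$ for $p<4/\gamma$, and the distance across an annulus has moments of all real orders \cite[Theorems 1.8 and 1.9]{DFGPS}. By H\"older's inequality, these bounds pass from the GFF to $\phi$.

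\paragraph{Setup.}
Until the last step we take $g=0$ and $r=2^{-k}$. For $P\in\mc P_k$ and $4\le R\le\infty$ define the \emph{height} $G_R(P)$, according to the sign, by
\begin{align*}
2^{-k\beta_+}e^{-\xi G_R(P)}&=\max\{D^R(x,y):x\in P,\ |x-y|\le2^{-k}\},\\
2^{-k\beta_-}e^{\xi G_R(P)}&=\min\{D_\phi(x,y):x\in P,\ |x-y|=2^{-k}\}.
\end{align*}
Here $D^R$ is the internal metric of $D_\phi$ on the interior of $B(x_P,R2^{-k})$. The properties above give
\[
G_R(P)\ge G_4(P)\ge V_k(x_P)-6o_k(x_P)-Y_P,
\]
with $Y_P$ as in Proposition \ref{prop:upper}. The proof of \eqref{eq:Xlow} also applies to $D_\phi$. So, as in Section \ref{sec:tight},
\begin{equation}\label{eq:tightD}
k^{3\xi/4}X^\pm(D_\phi,2^{-k})\quad\text{is tight in }(0,\infty).
\end{equation}

Next let $V^\delta=2|\log\delta|\mp\phi_\delta$. Apply \eqref{eq:upper} with $a=\frac18\log k$ and $Y_P=\sup_{2^{-k-1}\le\delta\le2^{-k}}\|\phi_\delta-\phi_{0,k}\|_P$. By Borel--Cantelli, $\min_KV^\delta\to\infty$ almost surely. As in \cite{DRSVa}, for $\mathsf S\subset K$ the integral
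\[
\int_{\mathsf S}(V^\delta+u)\,\delta^{-2}e^{-2V^\delta}\,1\{V^{\delta'}\ge-u\text{ for all }\delta'\ge\delta\}\,dx
\]
is a nonnegative martingale of mean $u|\mathsf S|$. Hence $Z(\mathsf S):=\lim\int_{\mathsf S}V^\delta\delta^{-2}e^{-2V^\delta}dx$ exists and is finite, and it tends to $0$ in probability as $|\mathsf S|\to0$.

Fix $t\in\R$ and $\eps>0$, and put $a=\frac34\log k+t$. We will approximate $\Pro(X^\pm(D_\phi,2^{-k})\le e^{-\xi a})$ by $\E\exp(-ce^{2t}Z(K))$. We choose $u$ with $\Pro(\mc B_u^c)\le\eps$, then $L$, then $R$ and $\rho^{-1}$, then $\ell$, each large enough given the previous ones. Constants may depend on $u$ and $L$, and locally uniformly on $t$. Throughout, $k$ is large.

\medskip\noindent\textit{Step 1:} Truncation. Let $T_P$ be the event that, at the point $x_P$,
\[
V_i\ge-u\ \ (i\le k/2),\qquad V_i\ge a-L\ \ (k/2<i\le k),\qquad V_k\le a+L.
\]
We claim that for large $L$ and every square $\mathsf S\subset K$,
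\begin{equation}\label{eq:trunc}
\limsup_k\Pro\big(\mc B_u,\ \exists P:\ x_P\in\mathsf S,\ G_4(P)\le a+1,\ T_P\text{ fails}\big)\le\eps|\mathsf S|.
\end{equation}
By \eqref{eq:barrier}, at a cost $C_ue^{-2L_0}|\mathsf S|$ we may assume that $V_j>a-L_0-(k-j)^{1/10}$ on $\mathsf S$ for all $j\le k$. As in the proof of \eqref{eq:upper}, the squares with $V_k>a+L_0$ then cost $C_u|\mathsf S|\sum_{z\ge L_0}(1+z)e^{-(p-2)z}$. Fix a large integer $L_0$. A remaining square violates $T_P$ only if $V_{k-i}<a-L$ for some $i$ with $(L-L_0)^{10}\le i<k/2$. At that time the walk is within $i^{1/10}$ of the curved barrier. By Lemma \ref{lem:ballot}, the first $k-i$ steps have $\hat\Pro$-probability at most $C_ui^{1/5}k^{-3/2}$, and the last $i$ steps at most $C_{L_0}i^{1/5-3/2}$. By \eqref{eq:tilt}, the expected number of such squares is at most $C_{u,L_0}|\mathsf S|\sum_{i\ge(L-L_0)^{10}}i^{-11/10}$. This proves \eqref{eq:trunc}.

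Suppose that $\chi\ge0$ and $Y$ depend only on the layers of index greater than $k-l$. Then
\begin{equation}\label{eq:TP}
4^k\,\E[\chi;T_P]\le C(1+l)^{3/2}\hat\E[\chi^2]^{1/2},\qquad4^k\,\Pro(T_P,\ |V_k+Y-a|\le\eta)\le C\eta\quad\text{if }l\le k/3.
\end{equation}
The first bound is \eqref{eq:tilt} with Lemma \ref{lem:ballot}. The second follows from the same splitting into thirds, the middle third now contributing $C\eta k^{-1/2}$. In particular $\Pro(T_P)\le C4^{-k}$.

\medskip\noindent\textit{Step 2:} Localization. Let $\Phi=\phi(x_P+2^{-k}\cdot)-\phi_{0,k}(x_P)$, and define $\Phi^\ell$ likewise from the layers of index greater than $k-\ell$. Call $P$ \emph{$\ell$-regular} if $\omega_{k-l}(x_P)\le\sqrt l$ for all $\ell\le l<k$. By \eqref{eq:TP}, the event that $T_P$ holds and $P$ is not $\ell$-regular has probability at most $C4^{-k}e^{-c\ell}$. If $P$ is $\ell$-regular, then
\begin{equation}\label{eq:rem}
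|(\Phi-\Phi^\ell)(y)|\le C\sqrt\ell\,2^{-\ell}|y|\quad\text{on }B(0,2^{\ell+1}).
\end{equation}

For the minus sign $G_R=G_\infty$. Consider the plus sign and $R=2^m$. If $G_R(P)\ne G_\infty(P)$, then the $D_\Phi$-distance across $B(0,R)\setminus B(0,R/2)$ is at most the diameter of $B(0,2)$ inside $B(0,4)$. For $m$-regular $P$, the same holds for $\Phi^m$ up to a factor $e^{C\sqrt m}$. Under $\hat\Pro$, the diameter for $\Phi^m$ has bounded mean. The distance across equals $2^{m\beta_+}e^{\xi(V_k-V_{k-m})}\chi$, where $\chi$ stochastically dominates the $D_\phi$-distance across $B(0,1)\setminus B(0,1/2)$, because the tilt adds a positive function. As $\beta_+>0$, the inequality for $\Phi^m$ has $\hat\Pro$-probability at most $Ce^{-cm}$. By \eqref{eq:TP}, for large $R$,
\begin{equation}\label{eq:loc}
\sum_{P\in\mc P_k^1}\Pro(T_P,\ G_R(P)\ne G_\infty(P))\le\eps.
\end{equation}

Call $P$ \emph{low} if $G_R(P)<a$. Let $J_P$ be the indicator that $T_P$ holds, that $P$ is low, and that no lexicographically earlier $P'$ with $|x_{P'}-x_P|\le R2^{-k}$ is low. For these $P'$ and for $P'=P$, the difference $G_R(P')-V_k(x_P)$ is a fixed function of $\Phi$ on $B(0,2R)$. It changes by at most $\|f\|_{B(0,2R)}$ when a continuous $f$ is added to $\Phi$. Define $J_P^\ell$ by evaluating these functions at $\Phi^\ell$. On $\ell$-regular squares, $J_P\ne J_P^\ell$ requires $T_P$ and that one of the $O(R^2)$ modified heights be within $CR\sqrt\ell\,2^{-\ell}$ of $a$. So \eqref{eq:TP} and \eqref{eq:rem} give, for large $\ell$ and all $\eta>0$,
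\begin{equation}\label{eq:J}
\limsup_k\sum_P\Pro(J_P\ne J_P^\ell)\le\eps,\qquad\limsup_k\sum_P\Pro(T_P,\ |G_R(P)-a|\le\eta)\le C\eta.
\end{equation}

\medskip\noindent\textit{Step 3:} Second moment. Let $F_i(P)=\Pro(T_P\mid\F_i)$. By \eqref{eq:tilt} and Lemma \ref{lem:ballot}, $4^{k-i}F_i$ is at most $C(1+k-i)^{-3/2}$ for $i>k/2$. For $i\le k/2$ it is at most $C(1+u+V_i)e^{-2V_i}1\{\min_{j\le i}V_j\ge-u\}$. Use $\E F_i\le C4^{-k}$ in the first case, and \eqref{eq:tilt} and Lemma \ref{lem:ballot} at level $i$ in the second. We get
\[
4^{2k-i}\,\E F_i^2\le C(1+i)^{-3/2}+C(1+k-i)^{-3/2}.
\]
The sum of $\kappa(2^i(x_P-x_{P'}))$ over $P'$ with $R2^{-k}<|x_P-x_{P'}|\le\rho$ is at most $C4^{k-i}\min(1,4^i\rho^2,4^{k-i}R^{-2})$. By \eqref{eq:geb},
\begin{equation}\label{eq:pairs}
\sum_{R2^{-k}<|x_P-x_{P'}|\le\rho}\Pro(T_P\cap T_{P'})\le C\sum_{i\ge0}\frac{\min(1,4^i\rho^2)+\min(1,4^iR^{-2})}{(1+i)^{3/2}}\le\eps
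\end{equation}
for large $R$ and small $\rho$. Stopping the martingales at a fixed level $N$ gives in the same way, for large $k$,
\begin{equation}\label{eq:pairsN}
\sum_{|x_P-x_{P'}|\le\rho}\E[F_N(P)F_N(P')]\le\eps.
\end{equation}

\medskip\noindent\textit{Step 4:} First moment. On the event that the constraints of $T_P$ hold up to time $k-\ell$,
\[
\hat\E[e^{2(V_k-a)}J_P^\ell\mid\F_{k-\ell}]=\zeta(V_{k-\ell}-a).
\]
Here $\zeta$ is a bounded function on $[-L,\infty)$ with Gaussian decay. By scaling, it depends only on $L,R,\ell$.

Fix $N$, assume that the constraints hold up to time $N$, and condition on $\F_N$. Consider the $\hat\Pro$-density at $z$ of $V_{k-\ell}-a$ on the event above. Split the time interval $[N,k-\ell]$ into thirds. Apply \eqref{eq:rw2} to the first third and, in reverse time, to the last. In the middle third the barrier has height $O(\log k)$, so the rescaled transition density converges boundedly to that of Brownian motion killed at $0$. Hence $k^{3/2}$ times the density converges to a constant multiple of $\mc R(V_N+u)\mc R(z+L)$, locally uniformly in $V_N$. By \eqref{eq:rw1} it is at most $C(1+V_N+u)(1+z+L)$. By \eqref{eq:tilt} and dominated convergence, on $\mc B_u$ and for every square $\mathsf S\subset K$,
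\begin{equation}\label{eq:intensity}
\lim_{N\to\infty}\lim_{k\to\infty}\sum_{x_P\in\mathsf S}\E[J_P^\ell\mid\F_N]=\lim_{N\to\infty}c_*e^{2t}\int_{\mathsf S}\mc R(V_N+u)\,\mu_N\,dx=c_*e^{2t}Z(\mathsf S),
\end{equation}
where $c_*$ depends only on $L,R,\ell$.

\medskip\noindent\textit{Step 5:} Poisson approximation. Choose finitely many disjoint closed squares $\mathsf S_j$ of diameter at most $\rho$ in the interior of $K$. Let $E_j$ be the event that some square centered in $\mathsf S_j$ is low. If the uncovered area is small enough, then \eqref{eq:trunc}, \eqref{eq:loc} and $\Pro(T_P)\le C4^{-k}$ show that $\bigcup_jE_j$ and $\{X^\pm(D_\phi,2^{-k})>e^{-\xi a}\}$ differ by an event of probability $O(\eps)$. Here and below, $O(\eps)$ has an absolute constant and refers to the limit $k\to\infty$ followed by $N\to\infty$.

Take disjoint open neighborhoods $\mathsf U_j$ of the $\mathsf S_j$. Near $\mathsf S_j$, subtract from $\phi$ the contribution of the noise in $\mathsf U_j^c\times(0,4^{-N})$. This is a continuous function there, and it tends to $0$ uniformly in probability as $N\to\infty$. Let $\tilde E_j$ be the event $E_j$ for the modified field. By locality, the $\tilde E_j$ are conditionally independent given $\F_N$. Put
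\[
\mc N_j=\sum_{x_P\in\mathsf S_j}J_P,\qquad p_j=\Pro(\tilde E_j\mid\F_N),\qquad q_j=\E[\mc N_j\mid\F_N].
\]

If $\mc N_j\ge1$, then $E_j$ occurs. Conversely, the first low square centered in $\mathsf S_j$ has $J_P=1$, unless it violates $T_P$ or is centered within $R2^{-k}$ of $\partial\mathsf S_j$. Also, $E_j$ and $\tilde E_j$ can differ only if the subtracted function exceeds $\eta$ in absolute value or some height is within $\eta$ of $a$. So \eqref{eq:trunc} and \eqref{eq:J} give
\[
\sum_j\Pro\big(\mc B_u\cap(\tilde E_j\,\triangle\,\{\mc N_j\ge1\})\big)=O(\eps).
\]
In this bound we may replace $\mc B_u$ by its $\F_N$-measurable version, which imposes the barrier up to level $N$ and decreases to $\mc B_u$. By \eqref{eq:pairs}, $\sum_j\E[\mc N_j(\mc N_j-1)]\le\eps$. Therefore $\sum_j\E[|p_j-q_j|;\mc B_u]=O(\eps)$. By \eqref{eq:pairsN}, $\sum_j\E q_j^2\le\eps$. Now use
\[
\Big|\prod_j(1-p_j)-e^{-\sum_jq_j}\Big|\le\sum_j\big(|p_j-q_j|+q_j^2\big),
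\]
together with \eqref{eq:J} and \eqref{eq:intensity}, and let the uncovered area tend to $0$. We obtain
\[
\limsup_k\Big|\Pro\big(X^\pm(D_\phi,2^{-k})\le e^{-\xi a}\big)-\E\exp\big(-c_*e^{2t}Z(K)\big)\Big|=O(\eps).
\]

The parameters can be chosen to work for all $|t|\le1/\eps$. By \eqref{eq:tightD}, this forces $Z(K)>0$ almost surely. Let $\eps\to0$ along a sequence for which $c_*$ converges in $[0,\infty]$. By \eqref{eq:tightD} again, its limit is neither $0$ nor $\infty$. Taking $s=(\log2)^{3\xi/4}e^{-\xi t}$ proves the theorem for $g=0$ along $r=2^{-k}$.

\medskip\noindent\textit{Step 6:} General $g$ and $r$. The argument is unchanged if $K$ is another square and a deterministic smooth $g$ is added as a layer of index $0$. The walks then start from the bounded values $\mp g(x)$, and the function $\zeta$ is the same. The parameters can be chosen to serve two such settings at once, so the limiting constant is the same in all of them. Conditioning on $g$ covers the random case.

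For $\theta\in(1/2,1]$ write $h(\theta\,\cdot)=\phi'+g'$, where $\phi'=(\phi-\phi_\theta)(\theta\,\cdot)$ has the law of $\phi$ and $g'$ is smooth and independent of $\phi'$. By scaling, $X^\pm(D_h,\theta2^{-k})$ is $\theta^{2\xi}$ times $X^\pm(D_{\phi'+g'},2^{-k})$ computed on $K/\theta$. Also $Z^\pm$ is $\theta^4$ times the corresponding mass of $K/\theta$. These factors cancel in the limit formula, which therefore holds along $r=\theta2^{-k}$. Finally, let $\theta$ range over a fine finite grid. The monotonicity of $M^\pm$ in $r$ and the continuity of the limit law give convergence as $r\to0$. \qed

\section{Appendix}

\subsection{Non-dyadic values of $\delta$}

Write $\delta=\theta2^{-n}$ with $\theta\in(1/2,1]$. The field $(\phi_\delta-\phi_\theta)(\theta\,\cdot)$ has the law of $\phi_{0,n}$, the norms $\|\phi_\theta\|_K$ are tight, and $\lambda_\delta\asymp\lambda_n$ by \cite[Section 6.2]{DDDF}. So, up to a tight bi-Lipschitz factor, $d_\delta(\theta\,\cdot,\theta\,\cdot)$ is a copy of the internal metric $\lambda_n^{-1}e^{\xi\phi_{0,n}}ds$ on $K/\theta$.

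Cover $K/\theta$ by nine unit squares contained in it, so that each set $B(x,1/4)\cap(K/\theta)$ lies in one of them. For $r\le1/4$, the value of $X^\pm$ on $K/\theta$ is at most the largest of its values on the nine squares. Larger $r$ are handled by monotonicity and the triangle inequality. The proof of \eqref{eq:Xlow} applies without change on $K/\theta$. Finally, replacing $r$ by $r/\theta$ shifts dyadic indices by at most one. Hence the estimates at a given scale, and \eqref{eq:sum} and \eqref{eq:div}, hold for $d_\delta$ up to tight factors and bounded shifts of the index. This is all that the proof of Theorem \ref{thm:main} requires.

\subsection{The mollified free field}

By \cite[Proposition 29]{DDDF}, for $\delta^2<1/2$ the two fields can be coupled so that $\|\phi_\delta-p_{\delta^2/2}*\mathring h\|_K$ has Gaussian tails uniformly in $\delta$. For the other values of $\delta$, both fields have tight supremum norms on $K$. The two internal metrics are therefore bi-Lipschitz equivalent with a tight constant, and the same estimates transfer. This completes the proof of Theorem \ref{thm:main}.

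\end{document}
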